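# Simple zeros of Epstein zeta functions on the critical line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that a positive proportion of the zeros of the Epstein zeta function of a positive definite integral binary quadratic form are simple and lie on the critical line. The proportion is bounded below by an absolute constant. This follows from a theorem on linear combinations of degree two $L$-functions, which also applies to cusp forms that are not Hecke eigenforms and to ideal classes of real quadratic fields.

## 1. Introduction

A Dirichlet series can have a functional equation of Riemann type and still vanish away from the critical line. The classical examples are the Epstein zeta functions
$$\zeta_Q(s)=\sum_{(m,n)\neq(0,0)}Q(m,n)^{-s},$$
where $Q$ is a positive definite integral binary quadratic form. The number $N_Q(T)$ of zeros with $0<\operatorname{Im}s\le T$ is asymptotic to $\pi^{-1}T\log T$. For fundamental discriminants of class number greater than one, Davenport and Heilbronn [DH] found infinitely many zeros in $\operatorname{Re}s>1$. Almost all zeros are nevertheless expected to be simple and on the critical line. Bombieri and Hejhal [BH] proved this assuming the Generalized Riemann Hypothesis (GRH) and a hypothesis on the spacing of zeros of Hecke $L$-functions.

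Unconditionally, Potter and Titchmarsh [PT] found infinitely many zeros on the line. Building on work of Selberg [Se2], Rezvyakova [Re] obtained a positive proportion for fundamental discriminants. Her argument counts sign changes, so it does not distinguish simple zeros from triple ones. It gives a proportion $\gg J^{-3}$, where $J$ is the number of Hecke $L$-functions that make up $\zeta_Q$.

We obtain simple zeros, in a proportion that does not depend on the form. For a Dirichlet series $F$, let $S_F(T)$ count the simple zeros $\frac12+i\gamma$ with $0<\gamma\le T$.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for every positive definite integral binary quadratic form $Q$,*
$$\liminf_{T\to\infty}\frac{S_{\zeta_Q}(T)}{N_Q(T)}\ge c.$$

The discriminant need not be fundamental. We do not compute $c$, which our proof makes very small.

### 1.1. Simple zeros and linear combinations of $L$-functions

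More than two thirds of the zeros of $\zeta(s)$ are now known to be simple and on the line; see [AF]. Lamzouri [La] has shown that, for suitable combinations of two Dirichlet $L$-functions, at least $31\%$ of the zeros are on the line and of odd order.

In degree two much less is known, even with an Euler product. Conrey, Ghosh and Gonek [CGG] found $\gg T^{6/11}$ simple zeros for the zeta function of a quadratic field. For holomorphic newforms, work of Conrey–Ghosh [CG] and Booker [Bo] led to de Faveri's bound $\Omega(T^{2/27-\varepsilon})$, with exponent $1/5-\varepsilon$ in level one [dF]; see also Pearce-Crump [PC]. On GRH, Milinovich and Ng [MN] obtained $T(\log T)^{-\varepsilon}$.

By a *primitive* $L$-function we mean one of the following, normalized to have critical line $\operatorname{Re}s=\frac12$:

- $L(s,\chi)$ for a primitive character $\chi$, including $\zeta(s)$;
- a *cuspidal* $L$-function, attached to a holomorphic newform or to a weight zero Maass newform satisfying the Ramanujan bound at every prime.

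We consider functions $F$ with a functional equation
$$\Lambda(s):=C^s\,\Gamma\Big(\frac{s+\kappa_1}2\Big)\Gamma\Big(\frac{s+\kappa_2}2\Big)F(s)=\omega\,\overline{\Lambda(1-\bar s)},\qquad C>0,\ |\omega|=1.\tag{1}$$

**Theorem 2.** *There is an absolute constant $c_0>0$ with the following property. Let each of $L_1,\dots,L_J$ be either cuspidal (put $\nu_j=1$) or a product of two primitive Dirichlet $L$-functions (put $\nu_j=2$). Assume that all the primitive factors occurring are distinct. Let $D_1,\dots,D_J$ be nonzero Dirichlet polynomials such that $F=\sum_jD_jL_j$ satisfies (1). Then*
$$\liminf_{T\to\infty}\frac{S_F(T)}{T\log T}\ge c_0\sum_{j\in\mathcal A}\mathbb P\big(\mathcal G_j>\mathcal G_i\text{ for all }i\ne j\big).$$
*Here the $\mathcal G_j$ are independent centred Gaussians of variance $\nu_j$, and $\mathcal A$ is the set of $j$ for which $L_j$ is cuspidal or has $\zeta$ as a factor.*

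### 1.2. A corollary on other Dirichlet series

**Corollary 3.** *(i) Let $F$ be the normalized $L$-series of a nonzero cusp form in $S_k(\Gamma_1(N))$, and suppose that $F$ satisfies (1). Then $\liminf S_F(T)/(T\log T)\ge c_0$.*

*(ii) If $F$ is the zeta function of an ideal class of a quadratic field, then $S_F(T)\gg_F T\log T$ for large $T$.*

Part (i) covers, for instance, every nonzero cusp form of level one with real coefficients.

### 1.3. Proof strategy

We detect simple zeros with an inequality. A real function $u$ without simple zeros satisfies $\|u'\|^2\le\frac35\|u\|\,\|u''\|$ in $L^2(\mathbb R)$, whereas for general $u$ the constant is $1$. This is in the spirit of Hall's use of Wirtinger's inequality to find large gaps between zeros [Ha].

After rescaling, the Hardy function of a cuspidal $L$-function has spectral density $\frac12$ on $[-1,1]$. For $\zeta(s)L(s,\chi)$ the density is $1-|x|$. The corresponding values of $\|u'\|^2/(\|u\|\|u''\|)$ are $\sqrt{5/9}$ and $\sqrt{5/12}$. Both exceed $\frac35$, and this remains true after we insert a very short mollifier of Selberg's type [Se1].

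If simple zeros were rare, we could cut them out and get a contradiction, provided that the cutting removed little of the $L^2$ mass. Fourth moments would guarantee this, but they are out of reach in degree two. It turns out to be enough to preserve the mass at frequencies $|x|>\frac12$. That part is a Dirichlet polynomial of length less than $T^{1/2}$, whose fourth moment is easy to bound.

For the linear combination we use the principle of Bombieri–Hejhal and Selberg that one term usually dominates the others. We run the whole argument conditionally on the short prime sums that decide which term this is, and this makes the constant absolute. The comparison with prime sums uses truncated exponentials, as in Harper [Hp] and Radziwiłł–Soundararajan [RS].

Section 2 collects mean value estimates, and Section 3 proves the inequality. Section 4 treats the mollified moments. Theorem 2 is proved in Section 5, and the remaining statements in Section 6.

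## 2. Background on $L$-functions and mean value estimates

Throughout, $T\to\infty$, $\mathcal L=\log T$ and $\ell=\log\log T$. Implied constants may depend on all fixed data, except when they are called absolute or carry a subscript listing their dependence. Terms $o(1)$, and the threshold for $T$, may always depend on all fixed data.

The local roots of our $L$-functions have modulus at most $1$. For primitive $L,L'$ with coefficients $\lambda,\lambda'$, Selberg's orthogonality relation is known (see [LWY]):
$$\sum_{p\le x}\frac{\lambda(p)\overline{\lambda'(p)}}p=\mathbf 1_{L=L'}\log\log x+O(1).\tag{2}$$

If $F$ satisfies (1), there is a phase $\vartheta_F$ for which $Z_F(t)=e^{i\vartheta_F(t)}F(\frac12+it)$ is real for large real $t$. By Stirling's formula, $\vartheta_F$ is holomorphic for large $\operatorname{Re}t$ and $|\operatorname{Im}t|\le1$. There $\vartheta_F'(t)=\log t+O(1)$, and $\vartheta_F^{(j)}(t)\ll|t|^{1-j}$ for $j\ge2$.

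### 2.1. Random Euler products

Let $X_p$ be independent and uniform on the unit circle, and extend to a completely multiplicative function $X(n)$. We write $\|\cdot\|_r$ for the $L^r$ norm of a random variable, and $\|\cdot\|$ for the norm of $L^2(\mathbb R)$.

A *polynomial of length $N$* is a sum $\Omega=\sum\omega_{h,k}X(h)\overline{X(k)}$ over coprime $h,k\le N$. Its value at $X_p=p^{-it}$ is denoted $\Omega(t)$. We have $\sum|\omega_{h,k}|\le N\|\Omega\|_2$. Hence, for fixed $\delta>0$ and $w\in C_c^\infty(\frac12,4)$, integration by parts gives
$$\int w(t/T)\Omega(t)\,dt=T\,\mathbb E\Omega\int w+O(T^{-10}\|\Omega\|_2)\qquad(N\le T^{1-\delta}).\tag{3}$$

Suppose that $Y=\sum Y_p$ has independent terms of mean zero, with $\sum\|Y_p\|_\infty^2\le V$. Hoeffding's inequality gives
$$\mathbb E\,e^{r\operatorname{Re}Y}\le e^{r^2V/2},\qquad \|Y\|_r\ll\sqrt{rV}\qquad(r\ge1).\tag{4}$$

For $L$ of degree at most two with local roots $u_i(p)$, put
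$$\mathcal E_x(\alpha)=\mathcal E_x(\alpha;L)=\prod_{p\le x}\prod_i\big(1-u_i(p)X_p\,p^{-1/2-\alpha}\big)^{-1}.$$
Powers are defined using the principal logarithm of each factor.

**Lemma 4.** *Let $x\ge3$, $|\operatorname{Re}\alpha|\le1/(10\log x)$, $|c|\le1$ and $\tau=|\alpha|\log x$. Then*
$$\big\|(\mathcal E_x(\alpha)/\mathcal E_x(0))^c-1\big\|_r\ll_r\tau(1+\tau)^{O_r(1)}.$$
*The same holds if the products are restricted to any subset of the primes.*

*Proof.* The logarithm $Y$ of the power is a sum of independent terms of mean zero and size $O(p^{-1/2}\min(1,|\alpha|\log p))$. By Mertens' estimates we may take $V\ll\log(1+\tau^2)$ in (4). Now use $|e^Y-1|\le|Y|(1+|e^Y|)$ and Cauchy–Schwarz. ∎

### 2.2. Twisted second moments

For Dirichlet series $U,V$ with coefficients $u,v$, let $\langle U,V\rangle_{h,k}$ be the value at $s=0$ of the continuation of
$$\sum_{hm=kn}u(m)v(n)(mn)^{-1/2-s}.$$
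We omit the subscripts when they are $h,k$. In this subsection $U_\alpha(s)=U(s+\alpha)$, and $\bar U$ is the series with conjugate coefficients.

Fix $B\ge1$, and assume that
$$|\alpha|,|\beta|\le2B/\mathcal L,\qquad|\alpha+\beta|\ge1/\mathcal L.$$
Let $w_T$ be smooth, with $w_T^{(j)}\ll T^{-j}$, and supported where $t/T$ lies in a fixed compact subset of $(\frac12,4)$.

**Lemma 5.** *For coprime $h,k\le T^{1/100}$,*
$$\int w_T(t)\Big(\frac hk\Big)^{-it}L(\tfrac12+\alpha+it)\bar L(\tfrac12+\beta-it)\,dt=\int w_T(t)\,\mathcal I(t)\,dt+O(T^{0.93})$$
*in the following two cases. The functions $c_i(t)$ do not depend on $h,k$.*

*(i) If $L$ is primitive of degree $d$, then*
$$\mathcal I=\langle L_\alpha,\bar L_\beta\rangle+c_1\langle L_{-\beta},\bar L_{-\alpha}\rangle,\qquad c_1=(1+o(1))T^{-d(\alpha+\beta)}.$$

*(ii) If $L=\zeta U$, where $U=L(\cdot,\chi)$ has conductor $q>1$, then*
$$\begin{aligned}\mathcal I={}&\langle\zeta_\alpha U_\alpha,\zeta_\beta\bar U_\beta\rangle+c_1c_2\langle\zeta_{-\beta}U_{-\beta},\zeta_{-\alpha}\bar U_{-\alpha}\rangle\\&+c_1\langle\zeta_{-\beta}U_\alpha,\zeta_{-\alpha}\bar U_\beta\rangle+c_2\langle\zeta_\alpha U_{-\beta},\zeta_\beta\bar U_{-\alpha}\rangle\\&+c_3\langle U_\alpha U_{-\beta},\zeta_\beta\zeta_{-\alpha}\rangle_{h,qk}+c_4\langle\zeta_\alpha\zeta_{-\beta},\bar U_\beta\bar U_{-\alpha}\rangle_{qh,k},\end{aligned}$$
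*with $c_1=(t/2\pi)^{-\alpha-\beta}$, $c_2=(qt/2\pi)^{-\alpha-\beta}$ and $c_3,c_4\ll_B1$.*

*Proof.* Part (ii) is Heap's formula [He, Theorem 1], with shifts $(\alpha,\alpha,\beta,\beta)$ and with its Euler products written as Dirichlet series. His error term is $O(T^{3/4+\varepsilon}(hk)^{7/8+\varepsilon})$. His assumption that the weight is non-negative is removed by linearity.

Part (i) follows a standard route; compare [Yo] and [Be]. Let $\gamma_t(s)$ be the gamma factor, including the conductor, of $L(\frac12+\alpha+it+s)\bar L(\frac12+\beta-it+s)$. Put
$$V(u,t)=\frac1{2\pi i}\int_{(1)}e^{s^2}\Big(1-\frac{4s^2}{(\alpha+\beta)^2}\Big)\frac{\gamma_t(s)}{\gamma_t(0)}u^{-s}\frac{ds}s,$$
$$\Sigma_{\alpha,\beta}=\sum_{m,n}\frac{\lambda(m)\overline{\lambda(n)}}{m^{1/2+\alpha+it}\,n^{1/2+\beta-it}}V(mn,t).$$
By the functional equation, the product of the two $L$-values is $\Sigma_{\alpha,\beta}+c_1(t)\Sigma_{-\beta,-\alpha}+O(T^{-10})$. Stirling's formula gives the estimate for $c_1$. It also gives $u^it^j\partial_u^i\partial_t^jV\ll\mathcal L^2(1+u/T^d)^{-A}$ for every $A$.

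For the terms with $hm=kn$, move the contour to $\operatorname{Re}s=-\frac18$. By Rankin–Selberg theory the diagonal series continues to this line with polynomial growth. Its only pole, at $2s=-\alpha-\beta$, is cancelled by the quadratic factor. The residue at $s=0$ gives the main term, with error $O(T^{7/8+\varepsilon})$.

The other terms are negligible unless $mn\le T^{d+\varepsilon}$ and $|\log(hm/kn)|\le T^{\varepsilon-1}$. No such terms exist when $d=1$. When $d=2$, localize smoothly to $hm\asymp kn\asymp Y\ll\sqrt{hk}\,T^{1+\varepsilon}$. Harcos [Hc, Theorem 1] proves that, for $l\ne0$,
$$\sum_{hm-kn=l}\lambda(m)\overline{\lambda(n)}\,W(hm,kn)\ll P^{11/10}Y^{9/10+\varepsilon},$$
whenever $W$ is supported in this range and $\partial_1^i\partial_2^jW\ll(P/Y)^{i+j}$, with $P\ge1$.

There are $O(YT^{\varepsilon-1})$ relevant values of $l$. On writing $(hm/kn)^{-it}=(1+l/kn)^{-it}$, our weight becomes $T^{1+\varepsilon}\sqrt{hk}/Y$ times such a $W$, with $P=T^\varepsilon$. The total is $O(hkT^{9/10+\varepsilon})$. ∎

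Let $\nu=1$ in case (i) and $\nu=2$ in case (ii). As $s\to1$,
$$\mathcal R(s):=\sum_m|\lambda(m)|^2m^{-s}=\prod_p\mathcal R_p(s)\sim\mathfrak r\,(s-1)^{-\nu}$$
for some $\mathfrak r>0$. For $x\le T$ with $x\to\infty$, put $\mathcal N_x=\mathfrak r\mathcal L^\nu\prod_{p\le x}\mathcal R_p(1)^{-1}$. Then
$$(\mathcal L/\log x)^\nu\ll\mathcal N_x\ll(\mathcal L/\log x)^\nu,\tag{5}$$
with an *absolute* constant in the lower bound. The upper bound follows from (2). For the lower bound take $s=1+1/\log x$, and note that $\mathcal R(s)\ge\prod_{p\le x}\mathcal R_p(s)\gg\prod_{p\le x}\mathcal R_p(1)$.

Now suppose that $h,k$ have no prime factor greater than $x$. Each bracket in Lemma 5 factors as
$$\langle U,V\rangle_{h,k}=\mathcal T\cdot\mathbb E\Big[X(h)\overline{X(k)}\,\mathcal E_x(0;U)\overline{\mathcal E_x(0;\bar V)}\Big],\tag{6}$$
where $\mathcal T=\langle U,V\rangle_{1,1}\prod_{p\le x}A_p^{-1}$ and $A_p=\sum_ju(p^j)v(p^j)p^{-j}$. Removing the shifts changes $\log A_p$ by $O_B(\log p/(p\mathcal L))$. Reading off the poles of $\langle U,V\rangle_{1,1}$, we find
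$$\mathcal T=\pm\frac{\mathcal N_x}{((\alpha+\beta)\mathcal L)^\nu}\exp\Big(O_B\Big(\frac{\log x}{\mathcal L}\Big)+o(1)\Big).\tag{7}$$
The signs are $+,-$ in case (i), and $+,+,-,-$ for the first four terms in case (ii).

For the last two terms in case (ii) we have $\mathcal T\ll_B1$. Indeed, without shifts $A_p$ is $(1-\chi(p)^2p^{-2})(1-\chi(p)/p)^{-4}$ or its conjugate, and $\prod_{p\le x}A_p$ converges to $\langle U,V\rangle_{1,1}$.

## 3. Functions without simple zeros

The integration by parts in the next proof is of a kind familiar from Bernis's work on the thin film equation [Bs].

**Lemma 6.** *Let $u\in C_c^2(\mathbb R)$ be real, and suppose that $u'$ vanishes wherever $u$ does. Then*
$$\|u'\|^2\le\tfrac35\|u\|\,\|u''\|.$$

*Proof.* By Cauchy–Schwarz it suffices to work on one component of $\{u\ne0\}$. We may assume that $u>0$ there. Both $u$ and $u'$ vanish at the endpoints.

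For $\eta>0$ put $v=u'^2/(u+\eta)$. Integrating the derivative of $u'^3/(u+\eta)$ gives $3\int vu''=\int v^2$. Hence $\int(u''-\frac23v)^2=\int u''^2$, and
$$\int u'^2\Big(1+\frac23\cdot\frac u{u+\eta}\Big)=-\int u\Big(u''-\frac23v\Big)\le\Big(\int u^2\int u''^2\Big)^{1/2}.$$
Let $\eta\to0$. ∎

Set $\mathsf p(x)=(x^2-0.09)(x^2-0.81)=x^4-0.9x^2+0.0729$. Since $0.9\cdot\frac35=2\cdot0.27$, every $u$ as in Lemma 6 satisfies
$$\mathcal Q(u):=\mathcal L^{-4}\|u''\|^2-0.9\,\mathcal L^{-2}\|u'\|^2+0.0729\,\|u\|^2\ge0.\tag{8}$$
Define probability measures on $[-1,1]$ by $d\mu_1=\frac12dx$ and $d\mu_2=(1-|x|)\,dx$.

**Lemma 7.** *There are smooth, real, even functions $\sigma_\pm$ and a number $0<\delta\le1/100$ such that:*

- *$\sigma_-$ is supported in $\frac12+\delta\le|x|\le1$, and $\sigma_+(x)=x^2$ for $|x|\ge2$;*
- *$\mathsf p\le\sigma_+^2-\sigma_-^2$ on $\mathbb R$;*
- *$\int\sigma_+^2\,d\mu_\nu<\int\sigma_-^2\,d\mu_\nu$ for $\nu=1,2$.*

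*Proof.* Let $I=[0,0.3]\cup[0.5,1]$. The following values are exact:
$$\int_I\mathsf p(x)\,dx=0.014256-0.0323=-0.018044,$$
$$\int_Ix\,\mathsf p(x)\,dx=0.0015795-0.0195375=-0.017958.$$
Thus $\int_{|x|\in I}\mathsf p\,d\mu_\nu$ equals $-0.018044$ for $\nu=1$ and $-0.000172$ for $\nu=2$.

Choose $\sigma_+\ge\sqrt{\max(\mathsf p,0)}$, uniformly close to this bound on $[-1,1]$ and equal to $x^2$ for $|x|\ge2$. Choose $\sigma_-$ compactly supported in $0.5<|x|<0.9$, with $0\le\sigma_-\le\sqrt{-\mathsf p}$ there and close to $\sqrt{-\mathsf p}$ in $L^2$. Then $\int(\sigma_+^2-\sigma_-^2)\,d\mu_\nu$ is as close as we wish to the negative numbers above. ∎

We fix $\sigma_\pm$ and $\delta$ once and for all. Write $\sigma(\partial)$ for the Fourier multiplier that multiplies $e^{ix\mathcal Lt}$ by $\sigma(x)$. If $\sigma(x)=\int\mathsf k(v)e^{ixv}dv$, then
$$\sigma(\partial)f(t)=\int\mathsf k(v)f(t+v/\mathcal L)\,dv.\tag{9}$$

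## 4. Mollified moments

We now work in the setting of Theorem 2. Fix an index in $\mathcal A$, say $j=1$, and write $L=L_1$, $\nu=\nu_1$ and $\vartheta=\vartheta_{L}$. From here on $\varepsilon$ is a small constant, which will be chosen absolutely. Put
$$M=T^{\delta/5},\qquad y=T^\varepsilon,\qquad z=T^{1/\ell^3},\qquad\mathcal N=2\mathcal N_y/\nu.$$

Fix a real smooth function $W(x)=\int\kappa(v)e^{-ivx}dv$, supported in $[-1,1]$, with $W(0)=1$. Our mollifier is
$$\mathbf R(\alpha)=\int\kappa(v)\,\mathcal E_y\Big(\alpha+\frac{iv}{\log M}\Big)^{-1/2}dv=\sum_{m\le M}\frac{b(m)X(m)}{m^{1/2+\alpha}}.$$
Here $b(m)\ll1$, since the coefficients of $L^{-1/2}$ have modulus at most $1$. Define
$$R(t)=\sum_{m\le M}\frac{b(m)}{m^{1/2+it}},\qquad\mathsf m(t)=R(t)\overline{R(\bar t)},\qquad g(t)=Z_L(t)\,\mathsf m(t).$$
These functions are holomorphic near the relevant part of the real axis. On that axis, $g$ is real and $\mathsf m\ge0$.

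Call $\Psi$ *admissible* if it is a non-negative polynomial in $(X_p)_{p\le z}$ of length $T^{o(1)}$, with $\|\Psi\|_2\ll1$.

Let $\Pi$ be a product of boundedly many factors of the forms
$$\mathcal E_y(\alpha;U)/\mathcal E_y(0;U),\qquad\mathbf R(\alpha)\,\mathcal E_y(0)^{1/2},$$
or their conjugates. Here $U$ is a primitive factor of $L$, the shifts satisfy $|\alpha|\le2B/\mathcal L$, and $\varepsilon\le1/(20B)$. We claim that, for admissible $\Psi$,
$$\mathbb E[\Psi\Pi]=(1+O_B(\varepsilon))\,\mathbb E\Psi+o(1),\tag{10}$$
and likewise with $|\Pi|$ in place of $\Pi$.

To see this, note that a factor of the second kind is an integral against $\kappa$ of ratios of the kind in Lemma 4, and that $\int\kappa=1$. Let $\Pi^\flat$ be obtained by deleting the primes $p\le z$ from every ratio. Lemma 4 and the inequalities of Minkowski and Hölder give
$$\|\Pi^\flat-1\|_2\ll_B\varepsilon,\qquad\|\Pi-\Pi^\flat\|_2\ll\ell^{-3}.$$
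Since $\Pi^\flat$ is independent of $\Psi$, the claim follows.

**Proposition 8.** *Let $\Psi$ be admissible, $0\le w\in C_c^\infty(\frac12,4)$, and $\varepsilon\le1/(20B)$. Put $K(v)=\int e^{ivx}d\mu_\nu(x)$. Uniformly for complex $a,b$ with $|a|,|b|\le B$,*
$$\frac1{\mathcal NT}\int w\Big(\frac tT\Big)\Psi(t)\,g\Big(t+\frac a{\mathcal L}\Big)g\Big(t+\frac b{\mathcal L}\Big)dt=\big(K(a-b)+O_B(\varepsilon)\big)\,\mathbb E\Psi\int w+o(1).$$

*Proof.* By the maximum principle we may take $|a|=B$ and $|b|=2B$. Put $v=a-b$, $\alpha=ia/\mathcal L$ and $\beta=-ib/\mathcal L$. Since $g(t+b/\mathcal L)=\overline{g(t+\bar b/\mathcal L)}$, we can apply Lemma 5 to each monomial of
$$\Omega=\Psi\,\mathbf R(\alpha)\overline{\mathbf R(-\bar\alpha)}\,\mathbf R(-\beta)\overline{\mathbf R(\bar\beta)}.$$
The weight is
$$w_T(t)=w(t/T)\,e^{i\vartheta(t+a/\mathcal L)-i\vartheta(t+b/\mathcal L)}=w(t/T)\,e^{iv}(1+o(1)).$$
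The length of $\Omega$ and $\|\Omega\|_2$ are both at most $M^2T^{o(1)}$, so the error terms contribute $o(T)$.

By (6), each main term to which (7) applies contains an expectation $\mathbb E[\Psi\Pi]$, which we evaluate by (10). Up to the stated error, these terms add up to $T\,\mathbb E\Psi\int w$ times
$$\mathcal N_y\,e^{iv}\,\frac{1-e^{-2iv}}{iv}\quad(\nu=1),\qquad\mathcal N_y\,e^{iv}\,\frac{1+e^{-2iv}-2e^{-iv}}{(iv)^2}\quad(\nu=2).$$
In both cases this is $\mathcal NK(v)$.

In the last two terms of Lemma 5(ii), the random variable has modulus $\Psi|\Pi|$. They therefore contribute $O_B(T\,\mathbb E\Psi\int w)+o(T)$. This is acceptable because $\mathcal N\gg\varepsilon^{-2}$ by (5). ∎

We next localize to the region where $L$ should dominate. With $\lambda_j$ the coefficients of $L_j$, put
$$P_j=\sum_{p\le z}\frac{\lambda_j(p)X_p}{\sqrt p},\qquad G=(G_1,\dots,G_J),\qquad G_j=\frac{\operatorname{Re}P_j}{\sqrt{\ell/2}}.$$
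By (2), (4) and the central limit theorem, all moments of $G$ converge to those of $\mathcal G=(\mathcal G_j)$.

Let $\mathcal C_j=\{x\in\mathbb R^J:x_j>x_i\text{ for all }i\ne j\}$. Choose $\Phi\in C_c^\infty(\mathcal C_1)$ with $0\le\Phi\le1$ and
$$\varrho:=\mathbb E\,\Phi(\mathcal G)^2\ge\tfrac12\,\mathbb P(\mathcal G\in\mathcal C_1).$$
Fix a nonzero $w\in C_c^\infty(1,2)$ with $0\le w\le1$, independently of all other data, and set
$$\phi(t)=w(t/T)\,\Phi(G(t)),\qquad f=\phi g,\qquad\mathcal M=\varrho\,\mathcal NT\int w^2.$$
By (5), $\mathcal M\gg\varrho T$ with an absolute constant.

**Proposition 9.** *For a suitable absolute $\varepsilon$, the following hold with absolute implied constants.*

*(a) We have $\|f^{(k)}\|\ll\mathcal L^k\sqrt{\mathcal M}$ for $k=0,1,2$, and*
$$\|\sigma_-(\partial)f\|-\|\sigma_+(\partial)f\|\gg\sqrt{\mathcal M}.$$

*(b) Uniformly for measurable $\mathcal S\subset\mathbb R$,*
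$$\|\mathbf 1_{\mathcal S}\,\sigma_-(\partial)f\|\ll(\varrho T\operatorname{meas}\mathcal S)^{1/4}+o(\sqrt T).$$

*Proof.* For every $\eta>0$ there are real polynomials $\Theta,\Theta^*$ on $\mathbb R^J$ with
$$0\le\Theta-\Phi^2\le\Theta^*,\qquad\mathbb E\,\Theta^*(\mathcal G)\le\eta.\tag{11}$$
To construct them, approximate $\Phi^2$ uniformly within $\eta/4$ by a real function whose Fourier transform lies in $C_c^\infty$. Its Taylor polynomial $\Theta_0$ of degree $2k-1$ satisfies
$$|\Phi^2-\Theta_0|\le\frac\eta4+\frac{(C|x|)^{2k}}{(2k)!}=:\frac12\Theta^*,$$
with $C$ independent of $k$. The last fraction has Gaussian mean tending to $0$ as $k\to\infty$. Take $k$ large and $\Theta=\Theta_0+\frac12\Theta^*$.

(a) Apply Proposition 8 with the weight $w^2$ and $\Psi=\Theta(G)$. The cost of replacing $\Theta$ by $\Phi^2$ is $O_B(\eta\mathcal NT)$. This follows from Cauchy–Schwarz and the same proposition for $\Theta^*(G)$, with the pairs $(a,\bar a)$ and $(b,\bar b)$. As $\eta$ is arbitrary,
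$$\int\phi(t)^2\,g\Big(t+\frac a{\mathcal L}\Big)g\Big(t+\frac b{\mathcal L}\Big)dt=\mathcal M\big(K(a-b)+O_B(\varepsilon)\big).\tag{12}$$

For bounded real $v$, the polynomials
$$|G(t)-G(t-v/\mathcal L)|^2,\qquad\mathcal L^{-2}|G'|^2,\qquad\mathcal L^{-4}\big(|G'|^4+|G''|^2\big)$$
are admissible and have mean $o(1)$, by (4) and $\log z=o(\mathcal L)$. Apply Proposition 8 to them, using Cauchy's estimates in $a,b$ where $g'$ occurs. This gives
$$\big\|(\phi(t+v/\mathcal L)-\phi(t))\,g(t+v/\mathcal L)\big\|=o(\sqrt T),\qquad\|f^{(k)}-\phi g^{(k)}\|=o(\mathcal L^k\sqrt T)\tag{13}$$
for $k\le2$. Combining (13) with (12) and its derivatives at $a=b=0$, we get
$$\int f(t)f(t+v/\mathcal L)\,dt=\mathcal M\big(K(v)+O_B(\varepsilon)\big)\qquad(-B\le v\le B),$$
$$\mathcal L^{-2k}\|f^{(k)}\|^2=\mathcal M\Big(\int x^{2k}d\mu_\nu+O_B(\varepsilon)\Big)\qquad(k\le2).$$

For $|v|>B$ we bound the first integral by $\|f\|^2$. The functions $\sigma_-^2$ and $\sigma_+^2-x^4$ lie in $C_c^\infty$. Plancherel's theorem and (9) therefore give
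$$\|\sigma_\pm(\partial)f\|^2=\mathcal M\Big(\int\sigma_\pm^2\,d\mu_\nu+O(1/B)+O_B(\varepsilon)\Big),$$
with an absolute constant in $O(1/B)$. By Lemma 7, part (a) follows on choosing $B$ large and then $\varepsilon$ small.

(b) Write $\sigma_0(x)=\sigma_-(x)\mathbf 1_{x>0}=\int\mathsf k(v)e^{ixv}dv$. As $f$ is real, $\sigma_-(\partial)f=2\operatorname{Re}\sigma_0(\partial)f$. In (9), replace $f(t+v/\mathcal L)$ by
$$\phi(t)\,e^{i\vartheta(t)+iv}\,L(\tfrac12+it+iv/\mathcal L)\,\mathsf m(t+v/\mathcal L).$$
The difference has norm $o(\sqrt T)$ for fixed $v$, by (13). It has norm $O(\sqrt T)$ for $|v|\le\sqrt T$, by Proposition 8, and is polynomially bounded in $T+|v|$ in general. Since $\mathsf k$ decays rapidly, the total error has norm $o(\sqrt T)$.

The function $\mathsf k$ is entire and decays rapidly in horizontal strips. We may thus expand $\mathsf m$ and move the contour to where the series for $L$ converges absolutely. A pole at $s=1$ contributes $O(T^{-10})$. The result is
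$$\big\|\sigma_0(\partial)f-\phi\,e^{i\vartheta}H\big\|=o(\sqrt T),$$
where
$$\begin{aligned}H&=\sum_{n,h,k}\frac{\lambda_1(n)b(h)\overline{b(k)}}{\sqrt{nhk}}\,\sigma_0\Big(1-\frac{\log(nh/k)}{\mathcal L}\Big)X(nh)\overline{X(k)}\\&=\int\mathsf k(v)e^{iv}\,\mathcal E_T(iv/\mathcal L)\,|\mathbf R(iv/\mathcal L)|^2\,dv.\end{aligned}$$

Only terms with $nh\le T^{1/2-\delta}M$ and $k\le M$ occur. Take $\Psi=\Theta(G)$ with $\eta=\varrho$ in (11). Then $\Psi|H|^4$ has length at most $T^{1-2\delta+o(1)}M^4\le T^{1-\delta}$, so (3) applies to it.

By Hölder's inequality,
$$\mathbb E\big[\Psi|H|^4\big]\ll\sup_v\,\mathbb E\Big[\Psi\,\big|\mathcal E_T(iv/\mathcal L)\,\mathbf R(iv/\mathcal L)^2\big|^4\Big].$$
Rotating the $X_p$ removes the shift and changes neither $\mathbb E\Psi$ nor $\|\Psi\|_2$. The primes in $(y,T]$ contribute an independent factor, whose mean is bounded in terms of $\varepsilon$ alone by (4). The primes up to $y$ are handled by (10). Hence $\int\phi^4|H|^4\,dt\ll\varrho T$ with an absolute constant. Part (b) now follows from Hölder's inequality. ∎

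## 5. Lower bound for the number of simple zeros

We first show that the prime sums $P_j$ control the sizes of the terms of $F$.

**Lemma 10.** *There is a constant $C$ such that, for all $t\in[T,2T]$ outside a set of measure $o(T)$, all $j$, and all complex $u$ with $|u|\le3/\mathcal L$,*
$$|L_j(\tfrac12+i(t+u))|\le\ell^Ce^{\operatorname{Re}P_j(t)},\qquad|R(t+u)|\le\ell^Ce^{-\operatorname{Re}P_1(t)/2}.$$
*Moreover $|D_1(\frac12+it)|\ge1/\ell$, and $|G(t+u)-G(t)|\le1/\ell$ for real $|u|\le1/\mathcal L$.*

*Proof.* Let $U$ be a primitive factor of some $L_j$, or $L_1$ itself, and let $P$ be its prime sum over $p\le z$. For $|c|\le1$ put $Y_c=\sum_{k\le\ell^2}(cP)^k/k!$. This polynomial has length at most $T^{1/\ell}$.

By (4), $\|P^k\|_4\le(O(k\ell))^{k/2}$, and so $\|Y_c-e^{cP}\|_4\ll e^{-\ell^2}$. This error is negligible, because all our Euler products have moments of size $e^{O(\ell)}$. Also by (4), the variables $(\mathcal E_z(0;U)e^{-P})^{\pm1}$ have bounded moments, and $\mathcal E_z(0)/\mathcal E_y(0)$ has moments of size $\ell^{O(1)}$. Together with Lemma 4, this gives
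$$\|Y_{-1}\,\mathcal E_z(\alpha;U)\|_2\ll1,\qquad\|Y_{1/2}\,\mathbf R(\alpha)\|_2\ll\ell^{O(1)}\qquad(|\alpha|\le8/\mathcal L),$$
where $U=L_1$ in the second bound. (We may assume that $\varepsilon\le1/80$.)

For primitive $U$, apply Lemma 5(i) to the monomials of $|Y_{-1}|^2$, with $|\alpha|=4/\mathcal L$ and $|\beta|=8/\mathcal L$. By (5), (6) and (7) with $x=z$, the integral is $O(T\ell^3)$. The maximum principle extends this bound to $\beta=\bar\alpha$. For the mollifier we use (3) instead. Thus, for $|u|=4/\mathcal L$,
$$\int_T^{2T}\big|Y_{-1}(t)\,U(\tfrac12+i(t+u))\big|^2dt\ll T\ell^3,\qquad\int_T^{2T}\big|Y_{1/2}(t)R(t+u)\big|^2dt\ll T\ell^{O(1)}.$$
By Cauchy's formula, the same bounds hold with a supremum over $|u|\le3/\mathcal L$ inside the integrals.

By (3), $|P(t)|\le\ell$ outside a set of measure $O(T/\ell)$, and then $Y_c(t)=(1+o(1))e^{cP(t)}$. Markov's inequality now gives the first two assertions.

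A nonzero polynomial on a torus vanishes only on a null set, so the assertion about $D_1$ follows from the Kronecker–Weyl theorem. The last assertion follows from Markov's inequality and the bound $\int_{T-1}^{2T+1}|G'|\,dt\ll T\log z$, a consequence of (3). ∎

*Proof of Theorem 2.* Let $\mathcal Z$ be the set of simple zeros $\gamma\in(T,2T)$ of $Z_F$ with $G(\gamma)\in\mathcal C_1$. Call an interval $[n/\mathcal L,(n+1)/\mathcal L]\subset[T,2T]$ *bad* if it lies entirely in the exceptional set of Lemma 10. There are $o(T\mathcal L)$ bad intervals. Let $\mathcal B$ be the union of $\mathcal Z$ and the bad intervals.

Let $A$ be a large absolute constant. By smoothing an indicator function, choose a smooth $\psi:\mathbb R\to[0,1]$ that vanishes near $\mathcal B$, equals $1$ at distance at least $A/\mathcal L$ from $\mathcal B$, and satisfies $\psi^{(k)}\ll(\mathcal L/A)^k$ for $k=1,2$, with absolute constants. Then
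$$\operatorname{meas}\{\psi\ne1\}\le2A\,|\mathcal Z|/\mathcal L+o(T).\tag{14}$$

In what follows, $D_j$ and $L_j$ are evaluated at $\frac12+it$. Put
$$u=\frac{\psi\,\phi\,\mathsf m}{|D_1|}\,Z_F.$$
Every point in the support of $\psi\phi$ is within $1/\mathcal L$ of a non-exceptional point $t_0$. So $|D_1|\gg1/\ell$ on this support, and the factor in front of $Z_F$ is smooth and non-negative. Where that factor is positive, $Z_F$ has no simple zero. Thus $u$ satisfies the hypothesis of Lemma 6, and $\mathcal Q(u)\ge0$ by (8).

We compare $u$ with $\psi f$. We have $u=\varpi\,\psi\,(f+\mathsf e)$, where
$$\varpi=e^{i(\vartheta_F-\vartheta)}\frac{D_1}{|D_1|},\qquad\mathsf e=\frac{\phi\,e^{i\vartheta}}{D_1}\sum_{j\ge2}D_j\,\mathsf m\,L_j.$$
On the support of $\psi\phi$ we have $|\varpi|=1$ and $\varpi',\varpi''\ll\ell^2$. Since $\Phi$ has compact support in $\mathcal C_1$, each point $t_0$ above satisfies $G_1(t_0)-G_j(t_0)\gg1$ for $j\ge2$. Lemma 10 and Cauchy's estimates then give
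$$(\mathsf mL_j)^{(k)}\ll\mathcal L^ke^{-c'\sqrt\ell}\qquad(j\ge2,\ k\le2)$$
on this support, for some $c'>0$. Also $\|\phi^{(k)}\|\ll\mathcal L^k\sqrt T$ by (3). Hence $\|(\psi\mathsf e)^{(k)}\|=o(\mathcal L^k\sqrt T)$ for $k\le2$.

With Proposition 9(a), this shows that $\mathcal Q(\psi f)=\mathcal Q(u)+o(T)\ge-o(T)$. By Plancherel's theorem and the inequality $\mathsf p\le\sigma_+^2-\sigma_-^2$,
$$\|\sigma_-(\partial)(\psi f)\|\le\|\sigma_+(\partial)(\psi f)\|+o(\sqrt T).\tag{15}$$

Next we move $\psi$ outside the multipliers. For $\sigma_-$ and $\sigma_+-x^2$, use (9) and the bound $\psi(t+v/\mathcal L)-\psi(t)\ll|v|/A$. For $x^2$, use Leibniz's rule. This gives
$$\|\sigma_\pm(\partial)(\psi f)-\psi\,\sigma_\pm(\partial)f\|\ll\sqrt{\mathcal M}/A$$
with an absolute constant. Therefore (15) implies
$$\|(1-\psi)\,\sigma_-(\partial)f\|\ge\|\sigma_-(\partial)f\|-\|\sigma_+(\partial)f\|-O(\sqrt{\mathcal M}/A)-o(\sqrt T).$$
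For large enough $A$, the right side is $\gg\sqrt{\varrho T}$ by Proposition 9(a). Part (b) then forces $\operatorname{meas}\{\psi\ne1\}\gg\varrho T$. By (14),
$$|\mathcal Z|\gg\mathbb P(\mathcal G\in\mathcal C_1)\,T\log T,$$
again with an absolute constant.

The same argument applies to every $j\in\mathcal A$. The function $G$ does not depend on the chosen index, and the cones $\mathcal C_j$ are disjoint. The resulting sets of simple zeros are therefore disjoint. Adding their sizes gives the required lower bound for $S_F(2T)$. ∎

## 6. Deducing Theorem 1 and Corollary 3 from Theorem 2

We use the theory of newforms [Mi, Chapter 4]. Every modular form on $\Gamma_1(N)$ of weight one, and every cusp form of any weight, is a finite combination of dilates of newforms and of Eisenstein series attached to pairs of primitive characters. Its normalized Dirichlet series is therefore of the shape $\sum D_jL_j$.

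*Proof of Theorem 1.* Scaling $Q$ does not change the zeros, so let $Q$ be primitive, of discriminant $\Delta<0$. The function $(\sqrt{|\Delta|}/2\pi)^s\Gamma(s)\zeta_Q(s)$ is invariant under $s\mapsto1-s$, so (1) holds.

Let $h$ be the class number of the order of discriminant $\Delta$, let $\mathfrak w$ be its number of units, and let $\mathfrak g$ be the number of real class characters. For a class character $\xi$, form the combination of theta series
$$\theta_\xi=\mathfrak w^{-1}\sum_{[Q']}\xi(Q')\,\theta_{Q'}=\theta_{\bar\xi}.$$
This is a modular form of weight one with first coefficient $1$. At primes not dividing $\Delta$ it is a Hecke eigenform, with eigenvalues given by the Artin $L$-function $L(s,\xi)$ of the corresponding ring class character. By strong multiplicity one, its Dirichlet series is $D_\xi(s)L(s,\xi)$ for a nonzero Dirichlet polynomial $D_\xi$. Hence
$$\zeta_Q(s)=\frac{\mathfrak w}h\sum_\xi\operatorname{Re}\xi(Q)\,D_\xi(s)L(s,\xi).$$

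Two of these $L$-functions coincide only when the characters are equal or conjugate. If $\xi$ is not real, then $L(s,\xi)$ is cuspidal. If $\xi$ is real, then $L(s,\xi)=L(s,\chi_1)L(s,\chi_2)$, where $\chi_1\chi_2$ is induced by the character of $\mathbb Q(\sqrt\Delta)$. Either of $\chi_1,\chi_2$ determines $\xi$, so no primitive factor is repeated.

Theorem 2 therefore applies, once conjugate characters are combined and zero terms are discarded. The trivial character gives a nonzero term with $\zeta$ as a factor. So the sum of probabilities $\pi_Q$ in that theorem is positive for every $Q$.

It remains to bound $\pi_Q$ from below uniformly. The characters with $\operatorname{Re}\xi(Q)=0$ form either the empty set or a nontrivial coset of $\{\xi:\xi(Q)^2=1\}$. So at least $(h/2-\mathfrak g)/2$ cuspidal terms remain. By genus theory and Siegel's theorem, $\mathfrak g=|\Delta|^{o(1)}$ and $h\ge|\Delta|^{1/2-o(1)}$.

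Consequently, with probability tending to $1$ as $|\Delta|\to\infty$, some $\mathcal G_j$ attached to a cuspidal term exceeds $\frac12\sqrt{\log|\Delta|}$, while none of the $\mathfrak g$ others does. Thus $\pi_Q\ge\frac12$ for all but finitely many classes of primitive forms, and $\inf_Q\pi_Q>0$. Since $N_Q(T)\sim\pi^{-1}T\log T$, the theorem follows. ∎

*Proof of Corollary 3.* In (i), every $L_j$ in the newform decomposition is cuspidal, so the probabilities in Theorem 2 add up to $1$.

In (ii), the imaginary case is contained in Theorem 1. For a real quadratic field, expand $F$ in class group $L$-functions. It satisfies (1) with $\kappa_1=\kappa_2=0$. The non-real characters give dihedral Maass newforms of weight zero, which satisfy the Ramanujan bound. The real characters give products of Dirichlet $L$-functions without repeated factors, as above. The trivial character occurs with a nonzero coefficient, so $\mathcal A$ is not empty and Theorem 2 applies. ∎
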